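\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E\,}
\newcommand{\R}{\mathbb R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Y}{\mathbf Y}
\newcommand{\G}{\mathbf G}
\newcommand{\V}{\mathbf V}
\newcommand{\RR}{\mathbf R}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\K}{\mathsf K}
\newcommand{\I}{\mathbb I}

\begin{document}
\title{\bf The Exact Rate of Convergence to the Marchenko--Pastur Distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}
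\maketitle

\begin{abstract}
Let $\mathbf X$ be an $n\times p$ matrix with independent real entries of mean zero and variance one, where $n/p\le1$ stays away from zero. Let $\Delta_n^*$ be the Kolmogorov distance between the empirical spectral distribution of $\frac1p\mathbf X\mathbf X^*$ and the Marchenko--Pastur law. We prove that if the fourth moments of the entries are bounded, then
\[
n\Delta_n^*=\frac{\sqrt2}{\pi}\Big(\log n-\frac34\log\log n\Big)+O_P(1).
\]
For identically distributed entries, a finite fourth moment is also necessary for this expansion. The analogous expansion is proved for the Laguerre ensemble at every $\beta>0$.
\end{abstract}

\section{Introduction}

Let $\mathbf X=(X_{jk})$ be an $n\times p$ matrix of independent real random variables with $\E X_{jk}=0$ and $\E X_{jk}^2=1$. Their laws may depend on $n,j,k$. Throughout, $p=p(n)$ and
\[
y:=n/p\in[y_0,1]\qquad\text{for a fixed }y_0>0.
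\]
Write $s_1^2\le\dots\le s_n^2$ for the eigenvalues of $\mathbf W=\frac1p\mathbf X\mathbf X^*$, and put $\mathcal F_n(x)=\frac1n\#\{j:s_j^2\le x\}$. With $a_\pm=1\pm\sqrt y$, the Marchenko--Pastur distribution function $G_y$ has density $(2\pi yx)^{-1}\sqrt{(x-a_-^2)(a_+^2-x)}$ on $[a_-^2,a_+^2]$. Our subject is
\[
\Delta_n^*=\sup_x|\mathcal F_n(x)-G_y(x)|.
\]

G\"otze and Tikhomirov proved $\Delta_n^*=O_P(n^{-1/2})$ in \cite{GT04}. In \cite{GT}, for entries with tails bounded by $\varkappa^{-1}\exp\{-t^\varkappa\}$, they showed that with high probability $\Delta_n^*$ is at most $n^{-1}\log^{4+4/\varkappa}n$, up to a power of $\log\log n$. See also Pillai and Yin \cite{PY}. For the expected distribution function the rate is $O(n^{-1})$ \cite{GT14}. Kafetzopoulos and Maltsev \cite{KM} obtained the bound $O_P(n^{-1}\log n)$ at each fixed $x$, for square complex matrices whose entries have bounded fourth moments and are $O(n^{1/4})$.

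For $\beta>0$ put
\[
\aaa_n=\frac1\pi\sqrt{\frac2\beta}\Big(\log n-\frac34\log\log n\Big).
\]
Except in Theorem \ref{laguerre} and its proof, $\beta=1$. Our main result determines $n\Delta_n^*$ up to a bounded error.

\begin{thm}\label{main}
If $\sup_{n,j,k}\E X_{jk}^4<\infty$, then the sequence $n\Delta_n^*-\aaa_n$ is tight.
\end{thm}

\begin{rem}
Define the quantiles $\gamma_{nj}$ by $G_y(\gamma_{nj})=j/n$. By \eqref{hd} below, an equivalent statement is
\[
\max_{1\le j\le n}n\,|G_y(s_j^2)-G_y(\gamma_{nj})|=\aaa_n+O_P(1).
\]
\end{rem}

The moment condition cannot be weakened.

\begin{thm}\label{necessary}
Let all $X_{jk}$ have one law, independent of $n$, with $\E X_{11}^4=\infty$. Then $n\Delta_n^*-\aaa_n\to+\infty$ in probability along a subsequence. Thus, for i.i.d.\ entries, $n\Delta_n^*-\aaa_n$ is tight if and only if $\E X_{11}^4<\infty$.
\end{thm}

Both theorems rest on the Gaussian case, which we treat for all $\beta$. The Laguerre $\beta$-ensemble is the law on $0<s_1<\dots<s_n$ with density proportional to
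\begin{equation}\label{lagdens}
\prod_{i<j}(s_j^2-s_i^2)^\beta\prod_js_j^{\beta(p-n+1)-1}e^{-\beta ps_j^2/2}.
\end{equation}
Real and complex Gaussian matrices correspond to $\beta=1$ and $\beta=2$.

\begin{thm}\label{laguerre}
Fix $\beta>0$ and $c_*\in(0,1]$, and let $J_n\subset\{1,\dots,n\}$ consist of at least $c_*n$ consecutive integers. Under \eqref{lagdens}, for either sign, the sequence
\[
\max_{j\in J_n}\pm\big(nG_y(s_j^2)-j\big)-\aaa_n
\]
is tight. In particular, so is $n\Delta_n^*-\aaa_n$.
\end{thm}

Expansions of this form were predicted by Fyodorov, Hiary and Keating \cite{FHK}. For the circular $\beta$-ensemble, tightness was proved by Chhaibi, Madaule and Najnudel \cite{CMN}. Their theorem is an input here and is the source of the constants in $\aaa_n$.

On the line, Claeys, Fahs, Lambert and Webb \cite{CFLW} found the leading term for unitarily invariant ensembles. Lu and Yue \cite{LuYue} recently did so for the Laguerre unitary ensemble with a hard edge. The closest work on general entries is by Bourgade, Lopatto and Zeitouni \cite{BLZ}. They obtain the leading term in the bulk for Wigner matrices with subexponential tails. They also compare with the Gaussian case up to a tight error when the entries have a Gaussian component of fixed size. Augeri and Zeitouni \cite{AZ} found the second-order term for the modulus of the characteristic polynomial of the Gaussian $\beta$-ensemble. To our knowledge, even the leading term in Theorem \ref{main} is new.

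We do not prove that $n\Delta_n^*-\aaa_n$ has a limit law; for the circular ensemble see \cite{PZ}. Also, our statements hold in probability, and they do not reproduce the superpolynomially small exceptional probability that accompanies the weaker rate of \cite{GT}.

To prove Theorem \ref{laguerre} we change variables so that the limiting density becomes constant, as in \cite{Sh,BFG}. On every scale, the force on a particle is then the sum of a monotone short-range term, a restoring term and an error. A barrier argument compares any two such systems, on a window of particles, up to a bounded error.

The passage to general entries follows the plan of \cite{BLZ}: a four moment comparison \cite{TV,EYY,LLM}, followed by Dyson Brownian motions with common noise \cite{BEYY}. The comparison permits only a short time $n^{-\epsilon}$, during which the fluctuations on larger scales do not relax. We therefore couple these fluctuations with Gaussian ones beforehand, up to an explicit correction that is bounded precisely under the fourth moment condition. The large entries are kept during the four moment comparison and are smoothed by the dynamics.

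\tableofcontents

\section{Kolmogorov distance and the symmetrized Marchenko--Pastur distribution}

Constants $C,c>0$ may depend on $y_0$, $\beta$, $c_*$ and the fourth moment bound. The exponents in $v^{-C}$, $\eta^{-C}$ and $n^{-c}$ are absolute. We write $\|\cdot\|_q$ for the $L^q$ norm of a random variable, and $z=u+iv$ with $v>0$. An event has \emph{overwhelming probability} if its complement has probability $O(n^{-q})$ for every $q$. Logarithms are principal, and $n$ is large.

For a real $n\times p$ matrix $\Y$ with singular values $s_1\le\dots\le s_n$, and for $x\ge0$, put
\[
N(x)=\#\{j:s_j\le x\},\quad U(x)=nG_y(x^2),\quad h=N-U,\quad D(\Y)=\sup_{x\ge0}|h(x)|.
\]
Then $n\Delta_n^*=D(p^{-1/2}\mathbf X)$. With $d_j=U(s_j)-j$ we have
\begin{equation}\label{hd}
\sup_{x\ge0}h(x)=\max_j(-d_j),\qquad \sup_{x\ge0}(-h(x))=1+\max_jd_j .
\end{equation}
The density $\rho(x)=U'(x)/n=(\pi yx)^{-1}\sqrt{(x^2-a_-^2)(a_+^2-x^2)}$ is bounded, so $U$ is $Cn$-Lipschitz. We extend $N,U,h$ to odd functions and put $\Sigma=\{x:a_-\le|x|\le a_+\}$.

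Let
\[
\V=\begin{bmatrix}0&\Y\\ \Y^*&0\end{bmatrix},\qquad \RR=(\V-z)^{-1},\qquad \bar k=n+k,
\]
and
\[
m_n=\frac1{2n}\int\frac{dN(x)}{x-z}=\frac1n\sum_{j\le n}R_{jj},\qquad S=\frac1{2n}\int\frac{dU(x)}{x-z},\qquad\Lambda=m_n-S .
\]
Note that $\frac1p\sum_kR_{\bar k\bar k}=ym_n+(y-1)/z$. With $w=z+(y-1)/z$, the Marchenko--Pastur equation reads $yS^2+wS+1=0$. Put
\[
\widehat S=yS+\frac{y-1}z=-\frac1{z+yS},\qquad\Omega=S\widehat S,\qquad b=w+2yS,\qquad b_n=b+y\Lambda .
\]
As in \cite{GT},
\begin{equation}\label{P}
P:=ym_n^2+wm_n+1=b_n\Lambda .
\end{equation}
We also use
\[
\LL(z)=\sum_j\log(s_j^2-z^2),\qquad Q(z)=-\im\LL(z)=\sum_j\Big(\arctan\frac{u-s_j}v+\arctan\frac{u+s_j}v\Big).
\]
Thus $Q/\pi$ is the Poisson integral of $N$. The next three lemmas are elementary and are proved in the Appendix.

\begin{lem}\label{MP}
\begin{enumerate}
\item[(i)] $|S|,|\Omega|\le y^{-1/2}$, $\ \Omega=-1-zS$, and $z^2=1+y+y\Omega+1/\Omega$.
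\item[(ii)] $b^2=(z^2-a_-^2)(z^2-a_+^2)/z^2$, and
\[
|b_n|\ge\max\{v,\,y\im m_n\},\qquad|\Lambda|\le C\big(1+\dist(u,\Sigma)/v\big)|b_n| .
\]
\item[(iii)] For $x\in(a_-,a_+)$ and $\gamma(x)=\min\{x-a_-,a_+-x\}$,
\[
\rho(x)\asymp\sqrt{\gamma(x)/x},\qquad|\rho^{(l)}|\le C_l\rho\gamma^{-l},\qquad\min\{U,n-U\}\asymp n\gamma\rho .
\]
\end{enumerate}
\end{lem}

\begin{lem}\label{smoothing}
For $v\le1$ we have $D(\Y)\le Cn\int_{-3}^3|\Lambda(u+iv)|\,du+Cn\sqrt v$.
\end{lem}

\begin{lem}[Helffer--Sj\"ostrand formula]\label{HS}
Let a real function $f$ be supported in an interval $J$, with $|f^{(l)}|\le|J|^{-l}$ for $l\le q+1$. There is a function $\tilde f$ on $J\times(0,|J|)$ such that $|\tilde f(z)|\le C_qv^q|J|^{-q-1}$ and
\[
f(x)=\re\iint\frac{\tilde f(z)}{x-z}\,du\,dv .
\]
Moreover, $\re\iint\tilde fg\,du\,dv=0$ if $g$ is analytic near $J\times[-|J|,|J|]$ and real on $J$.
\end{lem}

\section{Truncation}\label{trunc}

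For $u\in[a_-,a_+]$ and $v\le1$ we have $(1-y)/|z|\le2$. Hence $w$, $S^{\pm1}$ and $\widehat S^{\pm1}$ are bounded there by a constant $C_0\ge1$. Fix $c_0>0$ with $4C_0c_0\le1$ and $8c_0^2\le\sqrt{y_0}$.

Call a sequence of matrices $\Y$ \emph{admissible} if the entries are independent and, uniformly in $j,k$,
\[
|\E Y_{jk}|+|\E Y_{jk}^2-p^{-1}|+\E Y_{jk}^4\le n^{-2+o(1)} .
\]
Define the truncated matrix by $Y_{jk}=p^{-1/2}X_{jk}\I\{|X_{jk}|\le c_0\sqrt p\}$, and let
\[
r_n=n\max_{j,k}\E X_{jk}^2\I\{|X_{jk}|>c_0\sqrt p\}.
\]
Changing one entry changes $N$ by at most one. Markov's inequality therefore gives
\begin{equation}\label{tr}
\E|n\Delta_n^*-D(\Y)|\le Cr_n,\qquad|\E Y_{jk}|+|\E Y_{jk}^2-p^{-1}|\le Cr_nn^{-2}.
\end{equation}
Under the conditions of Theorem \ref{main} we have $r_n\le C$ and $\E Y_{jk}^4\le Cn^{-2}$, so $\Y$ is admissible.

\section{Entries of resolvent matrices}

For a set $B$ of indices, $\RR^{(B)}$ is the resolvent of $\V$ with the rows and columns in $B$ deleted. Extended by zeros, it differs from $\RR$ by a matrix of rank at most $|B|$ and norm at most $2/v$. Hence their partial traces differ by $O(|B|/v)$. We have
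\begin{equation}\label{ups}
R_{j\bar k}=-R_{jj}\Upsilon_{jk},\qquad\Upsilon_{jk}=\sum_lY_{jl}R^{(j)}_{\bar l\bar k}.
\end{equation}

\begin{lem}\label{global}
Let $\Y$ be admissible, possibly with one entry replaced by zero. The $L^2$ norms of
\[
\Lambda,\quad R_{jj}-S,\quad R_{\bar k\bar k}-\widehat S,\quad\log R_{jj}-\log S,\quad\log R_{\bar k\bar k}-\log\widehat S,\quad\Upsilon_{jk},\quad R_{j\bar k}
\]
are at most $n^{-1/2+o(1)}(1+v^{-C})$. Moreover, $\E D(\Y)\le n^{1-c}$.
\end{lem}

\begin{proof}
By Schur's formula,
\[
-1/R_{jj}=z+\sum_{k,l}Y_{jk}Y_{jl}R^{(j)}_{\bar k\bar l}=:w+ym_n+\varepsilon_j .
\]
Computing second moments over row $j$ gives $\|\varepsilon_j\|_2+\|\Upsilon_{jk}\|_2\le n^{-1/2+o(1)}/v$. Since $P=-\frac1n\sum_j\varepsilon_jR_{jj}$ and $|b_n|\ge v$, the bound on $\Lambda$ follows from \eqref{P}.

Next, $1/S-1/R_{jj}=y\Lambda+\varepsilon_j$, and both $1/S$ and $1/R_{jj}$ have imaginary part at most $-v$. This bounds $R_{jj}-S$ and $\log R_{jj}-\log S$. Column indices are treated in the same way, and $R_{j\bar k}$ is bounded by \eqref{ups}. The last claim follows from Lemma \ref{smoothing}, with $v$ a small negative power of $n$.
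\end{proof}

Put $\vartheta=n^{-1/100}$. Call a deterministic matrix $\mathbf A$ \emph{sparse} if its entries are bounded by $c_0$, at most $n^{1/10}$ of them are nonzero, and no row or column has two nonzero entries. The separate treatment of large entries goes back to \cite{LY,Agg}, and the induction on $v$ below follows \cite{BK}.

\begin{lem}\label{local}
Let $\Y=\mathbf A+(\xi_{jk})$, where $\mathbf A$ is sparse and the $\xi_{jk}$ are independent with $|\xi_{jk}|\le\vartheta$. Suppose that $|\E\xi_{jk}|+|\E\xi_{jk}^2-p^{-1}|\le Cn^{-3/2}$ whenever $A_{jk}=0$. Then, for every $\delta'>0$, with overwhelming probability all entries of $\RR(u+i/n)$, $u\in[a_-,a_+]$, are bounded by $n^{\delta'}$. The estimate is uniform in $\mathbf A$ and in the laws of the $\xi_{jk}$.
\end{lem}

\begin{proof}
By a net argument we may fix $u$. Partition the indices into blocks $B$: the pairs $\{j,\bar k\}$ with $A_{jk}\ne0$, and singletons. Let $\Gamma(v)$ be the largest modulus of an entry of $\RR$ or of any $\RR^{(B)}$. The identity $\sum_l|R_{il}|^2=\im R_{ii}/v$ gives $|\Gamma'|\le\Gamma/v$, so
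\begin{equation}\label{mono}
v\Gamma(v)\ \text{ is nondecreasing.}
\end{equation}
Fix $\delta\le10^{-4}$ and $v\in[n^{-1+100\delta},1]$. We show that if $\Gamma(v)\le n^{2\delta}$ with overwhelming probability, then $\Gamma(v)\le C$ with overwhelming probability. Starting from $v=1$ and using \eqref{mono} in steps of ratio $n^{-\delta}$, we then get $\Gamma(1/n)\le Cn^{100\delta}$, which proves the lemma.

We use the large deviation bounds of \cite[Lemma 3.8]{EKYY}. Consider $O(n)$ independent centered variables of size $O(\vartheta)$ and variance $O(1/n)$. With overwhelming probability and up to a factor $n^\delta$, a linear form in them with coefficients $c_k$ is at most
\[
\vartheta\max|c_k|+\Big(n^{-1}\sum|c_k|^2\Big)^{1/2}.
\]
In the same sense, a centered quadratic or bilinear form with coefficients $c_{kl}$ is at most $\vartheta\max|c_{kl}|+n^{-1}(\sum|c_{kl}|^2)^{1/2}$. For coefficients taken from $\RR^{(B)}$ these bounds are $O(n^{-40\delta})$. The errors in the means and variances contribute $O(n^{-1/2+3\delta})$.

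The block $\V_{BB^c}$ contains no nonzero entry of $\mathbf A$. Schur's formula therefore yields
\[
(\RR_{BB})^{-1}=\V_{BB}-z-\V_{BB^c}\RR^{(B)}\V_{B^cB}=\V_{BB}-\mathbf D_B+O(n^{-40\delta}),
\]
where $\mathbf D_B$ is diagonal, with $w+ym_n$ at a row index and $z+ym_n$ at a column index. Thus $1+(w+ym_n)R_{jj}$ is $O(n^{-38\delta})$ for singleton rows. It is $O(n^{4\delta})$ for the at most $n^{1/10}$ other rows. Hence $P=o(1)$, and Lemma \ref{MP}(ii) gives $|\Lambda|^2\le C|P|=o(1)$.

So the diagonal entries of $-\mathbf D_B$ are $1/S+o(1)$ and $1/\widehat S+o(1)$. By the choice of $c_0$, both $\RR_{BB}$ and its inverse are bounded. The entries of $\RR_{BB^c}=-\RR_{BB}\V_{BB^c}\RR^{(B)}$ are $o(1)$ by the bound for linear forms. Finally, $\RR^{(B)}=\RR_{B^cB^c}-\RR_{B^cB}(\RR_{BB})^{-1}\RR_{BB^c}$ has bounded entries.
\end{proof}

\section{Proof of Theorem \ref{main}}

Fix a sufficiently small absolute constant $\epsilon>0$ and put
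\[
t=n^{-\epsilon},\qquad\kappa=t^3,\qquad\eta=t^4,\qquad\mathbb D=\{z:|z|\le10,\ v\ge\eta\}.
\]
The only requirement on $\epsilon$ is that the finitely many quantities of the form $n^{-c}\eta^{-C}$ below tend to zero.

Let $\G$ denote an $n\times p$ matrix of i.i.d.\ $\mathcal N(0,1/p)$ entries. Given $\Y_0$, let $\Y_\tau$ solve
\[
d\Y_\tau=p^{-1/2}d\mathbf B_\tau-\tfrac12\Y_\tau\,d\tau,
\]
where $\mathbf B$ is an independent matrix of standard Brownian motions. In law, $\Y_t=e^{-t/2}\Y_0+\sqrt{1-e^{-t}}\,\G$ with $\G$ independent of $\Y_0$. The following three propositions are proved in Sections \ref{secA}--\ref{secC}.

\begin{prop}\label{A}
Let $\Y$ be admissible with $|Y_{jk}|\le c_0$. There is an admissible $\Y_0$, with absolutely continuous entries bounded by $2c_0$, such that uniformly in $r$
\[
\Pr\{D(\Y)\ge r+C\}-o(1)\le\Pr\{D(\Y_t)\ge r\}\le\Pr\{D(\Y)\ge r-C\}+o(1).
\]
Up to errors $o(n^{-2})$, its entries satisfy
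\begin{equation}\label{mom}
\E Y_{0,jk}^2-p^{-1}=\E Y_{jk}^2-p^{-1},\qquad\E Y_{0,jk}^4=\E Y_{jk}^4,\qquad\E Y_{0,jk}^6\le\E Y_{jk}^6 .
\end{equation}
\end{prop}

\begin{prop}\label{B}
An admissible $\Y_0$ with entries bounded by $2c_0$ can be coupled with $\G$ so that
\[
\sup_{z\in\mathbb D}\Big|\LL_{\Y_0}-\LL_{\G}-n\Omega-\sum_{j,k}\log(1-Y_{0,jk}^2\Omega)\Big|=O_P(1).
\]
\end{prop}

For Theorem \ref{necessary} we need a slightly wider class of Gaussian matrices. Let $\G^{l,\alpha}$ be obtained from $\G$ by deleting $l$ rows and $l$ columns and multiplying by $(1+\alpha/n)^{1/2}$, where $0\le l,\alpha\le n^{o(1)}$.

\begin{prop}\label{C}
Let $\Y_0^1,\Y_0^2$ be defined on one probability space and have $n_1,n_2$ rows. Suppose that one of them has the law of $\G^{l,\alpha}$, and that the other is an admissible $n\times p$ matrix with absolutely continuous entries bounded by $2c_0$. Let $k$ be an integer with $(n_2-n_1)_+\le k\le n^{o(1)}$. Then the singular values of $\Y_t^1$ and $\Y_t^2$ can be coupled so that, outside an event of probability $o(1)$, the conditions
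\begin{equation}\label{hyp}
|\LL_0^1-\LL_0^2|\le t^{-1/2}\ \text{ on }\mathbb D,\qquad Q_0^1-Q_0^2\ge-\pi(k-1)\ \text{ on }\mathbb D\cap\{u\ge0\}
\end{equation}
imply that $N_t^1(x+1/n)\ge N_t^2(x)-k$ for all $x\ge0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Y$ be the truncated matrix, and take $\Y_0$ from Proposition \ref{A}. By \eqref{tr} it suffices to show that $D(\Y_t)-\aaa_n$ is tight.

By \eqref{tr} and \eqref{mom}, both $\sum Y_{0,jk}^2-n$ and $\sum Y_{0,jk}^4$ are $O_P(1)$. Since $|Y_{0,jk}^2\Omega|\le\frac12$, Proposition \ref{B} gives $\sup_{\mathbb D}|\LL_{\Y_0}-\LL_{\G}|=O_P(1)$. Hence, for a large fixed $k$, condition \eqref{hyp} holds with probability as close to one as we wish, for both orderings of the pair $\Y_0,\G$.

Apply Proposition \ref{C} and recall that $U$ is $Cn$-Lipschitz. With extrema taken over $x\ge0$, the first ordering gives
\[
\sup h_{\Y_t}\ge\sup h_{\G_t}-k-C,\qquad\inf h_{\Y_t}\ge\inf h_{\G_t}-k-C.
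\]
The second gives, in another coupling, $\sup h_{\Y_t}\le\sup h_{\G_t}+k+C$. The matrix $\G_t$ has the law of $\G$, so Theorem \ref{laguerre} and \eqref{hd} complete the proof.
\end{proof}

\section{The proof of Theorem \ref{laguerre}}

In this section $\beta>0$ is arbitrary.

\subsection{The circular ensemble}

The circular $\beta$-ensemble consists of $n$ points $e^{is_j}$ with density proportional to $\prod_{j<l}|e^{is_j}-e^{is_l}|^\beta$. We label them as follows. Put $U(x)=nx/(2\pi)$, $d_j=U(s_j)-j$ and $\sigma=\frac1n\sum_{j=1}^nd_j$. Let $\omega$ be the standard normal density convolved with $\I_{[0,1]}$. On $\{s_1<\dots<s_n<s_1+2\pi\}\subset\R^n$ take the density proportional to
\[
\omega(\sigma)\prod_{j<l}|e^{is_j}-e^{is_l}|^\beta,
\]
and put $s_{j+n}=s_j+2\pi$.

Shifting the labels changes $\sigma$ by one, and $\sum_{m\in\mathbb Z}\omega(\sigma+m)=1$. So the points do form the circular ensemble. The law of $(d_j)$ is invariant under shifts of $j$. The variable $\sigma$ has density $\omega$, and $|(\log\omega)'(\sigma)|\le1+|\sigma|$.

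For this ensemble put $\Sigma=\R$ and $h(x)=\max\{j:s_j\le x\}-U(x)$. This function is periodic with mean $\bar h=-\sigma-\frac12$, and
\[
\pi(h(x)-\bar h)=\sum_{j=1}^n\im\log(1-e^{i(s_j-x)}).
\]
By \cite[Theorem 1.2]{CMN}, the supremum over $x$ of the right side, and that of its negative, are both equal to $\pi\aaa_n+O_P(1)$. Hence there is a constant $K_0$ such that, for either sign and all large $n$,
\begin{equation}\label{CMN}
\Pr\big\{|\max_j(\pm d_j)-\aaa_n|<K_0\big\}\ge\tfrac12 .
\end{equation}

\subsection{Smooth linear statistics}

The next lemma uses the loop equation method of \cite{BMP}, with the test function of \cite{GT}.

\begin{lem}\label{loop}
In both ensembles, for all $z$ and $q\ge1$,
\[
\Big\|\int\frac{dh(x)}{x-z}\Big\|_q\le\frac{C_q}v\Big(1+\frac{\dist(u,\Sigma)}v\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
In the Laguerre case the integral equals $2n\Lambda$. Integrate by parts in \eqref{lagdens} along the vector field $c_j=2s_j/(s_j^2-z^2)$, which vanishes at $s_j=0$. For smooth symmetric $g$ with bounded derivatives this gives
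\begin{equation}\label{loopeq}
\E Pg=\frac{\beta-2}{2\beta p}\,\E\Big(m_n'+\frac{m_n}z\Big)g+\frac1{2\beta np}\,\E\sum_jc_j\partial_jg .
\end{equation}
From the definition of $m_n$ we have $|m_n'|,|m_n/z|\le\im m_n/v$ and $\sum_j|c_j\partial_jm_n|\le2\im m_n/v^2$. Take $g=\bar\Lambda|\Lambda|^{q-2}/b_n$ with $q$ even. Then
\[
Pg=|\Lambda|^q,\qquad|\partial_jg|\le\frac{|\partial_jm_n|}{|b_n|}\,|\Lambda|^{q-2}\Big(q+\frac{|\Lambda|}{|b_n|}\Big).
\]
Lemma \ref{MP}(ii) now gives
\[
\E|\Lambda|^q\le\frac C{nv}\,\E|\Lambda|^{q-1}+\frac{C(q+\dist(u,\Sigma)/v)}{(nv)^2}\,\E|\Lambda|^{q-2},
\]
and H\"older's inequality gives the claim.

In the circular case let $c_j=\cot\frac{s_j-z}2$, $m_n=\frac1n\sum c_j$, $\Lambda=m_n-i$, $b_n=m_n+i$ and $P=b_n\Lambda$. The integral equals $n\Lambda/2$. Integration by parts on the torus gives
\[
\E Pg=\frac{\beta-2}{\beta n^2}\,\E g\sum_j(1+c_j^2)+\frac4{\beta n^2}\,\E\sum_jc_j\partial_jg .
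\]
Here $|1+c_j^2|=2\im c_j/\sinh v$ and $|c_j|\le\coth(v/2)$, so again $\sum|c_j\partial_jm_n|\le2\im m_n/v^2$. Also $|b_n|\ge\max\{\im m_n,|\Lambda|\}$. The same choice of $g$ concludes the proof.
\end{proof}

For an interval $J$, let $\zeta(J)$ be the supremum of $|\int f\,dh|$ over all $f$ supported in $J$ with $|f^{(l)}|\le|J|^{-l}$ for $l\le4$. Lemmas \ref{HS} and \ref{loop} give
\begin{equation}\label{zeta}
\|\zeta(J)\|_q\le C_q\qquad\text{whenever }J\cap\Sigma\ne\emptyset .
\end{equation}
We exclude outliers by the first moment argument of \cite{HT}.

\begin{lem}\label{outlier}
In the Laguerre ensemble, let $x_0\in(a_-,a_+)$ and $\gamma_0=\gamma(x_0)$. Put $\mathcal O=\{s_n<a_++\gamma_0\}$ if $x_0\ge1$, and $\mathcal O=\{s_1>a_--\gamma_0\}$ otherwise. Then $\Pr(\mathcal O^c)\le C/(n\gamma_0\rho(x_0))$.
\end{lem}

\begin{proof}
Split the forbidden part of $[0,\infty)$ into pieces on which the distance to the relevant edge lies in $[\xi,2\xi]$, where $\xi=2^m\gamma_0$, $m\ge0$. At the lower edge only $\xi\le a_-$ occurs. Let $J$ be the $\xi/2$-neighborhood of a piece. Let $f\ge0$ be a bump function on the scale $\xi$, supported in $J$ and equal to one on the piece.

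On $J\times(0,|J|)$, Lemma \ref{MP} gives $|b|^2\ge c\xi$ at the upper edge and $|b|^2\ge c\xi/a_-$ at the lower edge. In both cases $|b|\ge c\rho(x_0)$. By \eqref{loopeq} with $g=1$, Lemma \ref{loop} and Cauchy's estimate for $\Lambda'$,
\[
2n\,\E\Lambda=\frac{(\beta-2)y}\beta\cdot\frac{S'+S/z}b+O\Big(\frac\xi{n|b|v^3}\Big).
\]
The first term is analytic off $\Sigma$ and real on $\R\setminus\Sigma$. By Lemma \ref{HS} with $q=3$, the expected number of points in the piece is at most $\E\int f\,dh\le C/(n\xi\rho(x_0))$. It remains to sum over $m$.
\end{proof}

\subsection{Windows}

A \emph{window} of either ensemble is given by a center $j_0$ and an integer size $L$, which we take larger than a suitable constant. Put $\Theta=\min\{j_0,n-j_0\}/L$ in the Laguerre case and $\Theta=n/L$ in the circular case. We always require $10\le\Theta\le L$. Define
\[
x_i=\frac{U(s_{j_0+i})-j_0}L,\qquad s(r)=U^{-1}(j_0+Lr),\qquad H(r)=h(s(r))\quad(|r|\le5).
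\]
On $[-5,5]$ we have $dH=\sum_i\delta_{x_i}-L\,dr$ and $d_{j_0+i}=Lx_i-i=-H(x_i)$.

In the Laguerre case take $\gamma_0$ and $\mathcal O$ from Lemma \ref{outlier}, applied at the point $s(0)$. Lemma \ref{MP}(iii) gives $n\gamma\rho\asymp\Theta L$ at $s(r)$, and hence $s'=L/(n\rho(s))\asymp\gamma(s)/\Theta$. It follows that $\gamma(s(r))\asymp\gamma_0$ and
\begin{equation}\label{reg}
s'(r)\asymp\gamma_0/\Theta,\qquad|s^{(l)}(r)|\le C_l\gamma_0/\Theta\quad(l\ge1),\qquad\Pr(\mathcal O^c)\le C/L .
\end{equation}
In the circular case \eqref{reg} holds with $\gamma_0=1$ and $\mathcal O$ the sure event. Let
\[
\mathcal E=\mathcal O\cap\{|Lx_i-i|\le L^{1/20}\text{ for all }|i|\le3L\}.
\]
On $\mathcal E$, let $\beta F_i$ be the derivative in $x_i$ of the logarithm of the conditional density of $x_i$ given the other particles.

Fix an odd function $\K$ that is smooth and nonincreasing on $(0,\infty)$, equals $1/r-1$ on $(0,\frac12]$, and vanishes on $[1,\infty)$. With $\K_\ell(r)=\ell^{-1}\K(r/\ell)$ we have
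\begin{equation}\label{split}
\frac1r=\K_\ell(r)+\frac1\ell\big(\sgn r-g(r/\ell)\big),
\end{equation}
where $g$ is smooth, vanishes near $0$, and equals $\sgn r-1/r$ for $|r|\ge1$.

\begin{lem}\label{force}
We have $\Pr(\mathcal E^c)\le C/L$. There is a function $Z$ of the configuration, with $\|Z\I_{\mathcal E}\|_q\le C_q\log\Theta$ for all $q$, such that on $\mathcal E$, whenever $|x_i|\le2$ and $0<\ell\le1$,
\begin{equation}\label{forceeq}
\Big|F_i-\sum_{j\ne i}\K_\ell(x_i-x_j)+\frac2\ell(Lx_i-i)\Big|\le Z\ell^{-3/2}.
\end{equation}
\end{lem}

\begin{proof}
\emph{Averages of $H$.} Let $Z_\ell$ be the supremum of $|\ell^{-1}\int f((r-r_0)/\ell)H(r)\,dr|$ over $|r_0|\le4$ and over $f$ supported in $[-1,1]$ with $\|f\|_{C^3}\le1$. By \eqref{reg}, each such quantity is the integral of $h$ against a bump function of bounded mass and width $\asymp\ell\gamma_0/\Theta$.

There is a reference bump of mass one and width $\asymp\gamma_0$, within distance $C\gamma_0$ of $s(0)$, whose integral against $h$ is known on $\mathcal O$. In the circular case take a bump with constant $2\pi$-periodization; the integral is $\bar h$. In the Laguerre case take
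\begin{itemize}
\item a bump on $[a_++\gamma_0,a_++2\gamma_0]$, if $s(0)\ge1$;
\item a bump on $[a_--2\gamma_0,a_--\gamma_0]$, if $s(0)<1$ and $a_-\ge2\gamma_0$;
\item an even bump on $[-\gamma_0,\gamma_0]$ otherwise.
\end{itemize}
In these three cases the integral is zero.

Pass from the given bump to a multiple of the reference bump by doubling the width $O(\log(\Theta/\ell))$ times, keeping the mass fixed. Each successive difference has mass zero. After integration by parts it contributes at most $C\zeta(J)$, for an interval $J$ of the corresponding length that contains $s(r_0)$. The same intervals serve all $r_0$ in a range of length $\ell$. Therefore \eqref{zeta} gives
\begin{equation}\label{Zl}
\|Z_\ell\I_{\mathcal O}\|_q\le C_q\ell^{-1/q}\log(\Theta/\ell).
\end{equation}
Summing over dyadic $\ell$, we see that $Z_*=\sup_{\ell\le1}\ell^{1/2}Z_\ell$ satisfies $\|Z_*\I_{\mathcal O}\|_q\le C_q\log\Theta$.

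Since $H(r)+Lr$ is nondecreasing, $\sup_{|r|\le4}|H|\le C(1+Z_{1/L})$. So \eqref{Zl} with large $q$ proves $\Pr(\mathcal E^c)\le C/L$.

\emph{The force.} Differentiate the density. In the Laguerre case use $\re b=0$ on $\Sigma$, that is, $\mathrm{p.v.}\int dU(x)/(s-x)=ps-(p-n)/s$. In the circular case use the partial fraction expansion of the cotangent. In both cases, by \eqref{reg},
\[
F_i=s'(x_i)\ \mathrm{p.v.}\!\int\frac{dh(x)}{s(x_i)-x}+O(1+|\sigma|).
\]
Here the atom at $s(x_i)$ is omitted, and $\sigma:=0$ in the Laguerre case.

Let $\chi(r)$ be a smooth cutoff, equal to one on $[-3,3]$ and supported in $[-4,4]$. Let $J_m$ be the interval of length $C2^m\gamma_0/\Theta$ centered at $s(0)$. By a dyadic partition of unity, the part of the integral outside the cutoff contributes at most $C\sum_{m\ge0}2^{-m}\zeta(J_m)$. Inside the cutoff, the function
\[
r\mapsto\frac{s'(x_i)}{s(x_i)-s(r)}-\frac1{x_i-r}
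\]
is bounded together with its derivatives. Hence
\[
F_i=\mathrm{p.v.}\!\int\frac{\chi(r)\,dH(r)}{x_i-r}+O\Big(1+|\sigma|+\sum_m2^{-m}\zeta(J_m)\Big).
\]

Now insert \eqref{split}. Since $\K_\ell$ is odd, it contributes $\sum_{j\ne i}\K_\ell(x_i-x_j)$. The remaining integrand $\varphi(r)$ jumps from $1/\ell$ to $-1/\ell$ at $r=x_i$, so it contributes
\[
\frac{H(x_i-)+H(x_i)}\ell-\int\varphi'H\,dr=-\frac{2(Lx_i-i)+1}\ell-\int\varphi'H\,dr .
\]
Here $\varphi'$ is smooth and its $l$th derivative is $O((\ell+|r-x_i|)^{-2-l})$. Another dyadic partition gives $|\int\varphi'H\,dr|\le CZ_*\ell^{-3/2}$. So we may take $Z=C(1+|\sigma|+Z_*+\sum_m2^{-m}\zeta(J_m))$.
\end{proof}

\subsection{The Key Lemma}

Fix a sign. The \emph{core} of a window is $\{j:|j-j_0|\le L\}$, and the \emph{maximum} of the window is the maximum of $\pm d_j$ over its core.

\begin{lem}\label{key}
Consider two ensembles with the same $\beta$, each circular or Laguerre, of arbitrary sizes. Let $M$ be the maximum of a window of size $L$ in the first. Let $M_1',\dots,M_k'$ be the maxima of windows of size $L$ in the second, whose centers are at mutual distance at least $4L$ (cyclically, in the circular case). Suppose that all these windows have $\Theta\le\Theta_*$. Then for all $r\in\R$ and $K\ge1$,
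\[
\Pr\{\max_\nu M_\nu'<r-K\}\le\Pr\{M<r\}^k+Ck\big(K^{-8}\log^{32}\Theta_*+L^{-1}\big).
\]
\end{lem}

\begin{proof}
The map $x_i\mapsto-x_{-i}$ preserves \eqref{forceeq}, so we take the plus sign. Fix one window of the second ensemble and mark its quantities with a prime. Let $I=\{i:|i|\le2L-L^{9/10}\}$. In each ensemble, call the particles other than $x_i$ or $x_i'$, $i\in I$, \emph{frozen}. It suffices to prove that
\begin{equation}\label{onestep}
\Pr(\mathcal B\cap\{M'<r-K\})\le\Pr(\mathcal B)\Pr\{M<r\}+C\big(K^{-8}\log^{32}\Theta_*+L^{-1}\big)
\end{equation}
for every event $\mathcal B$ determined by the frozen particles of the second ensemble. Indeed, the maxima of the other windows are so determined, and the lemma follows by induction.

\emph{The coupling.} For $|r|<2$ put $\phi(r)=1/(4-r^2)$ and $\psi(r)=r+\phi(r)/L$. On $\mathcal E'$ the map $\psi$ is increasing on the range of the $x_i'$, $i\in I$. Put
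\[
\tilde x_i=\psi(x_i'),\qquad\delta_i=L(x_i-\tilde x_i)=(Lx_i-i)-(Lx_i'-i)-\phi(x_i'),\qquad\delta_*=\max_{i\in I}(\delta_i)_+ .
\]
Condition the two ensembles on $\mathcal E$ and $\mathcal E'$. Condition also on the gaps in $(x_i)_{i\in I}$ and in $(\tilde x_i)_{i\in I}$, and the distances to the adjacent frozen particles, being at least $\varepsilon_0$. For small enough $\varepsilon_0>0$, this changes both laws by at most $C/L$ in total variation.

Given the frozen particles, each of the vectors $x$ and $\tilde x$ now has a smooth positive density on a compact convex polytope. The logarithmic derivatives of these densities, divided by $\beta$, are $F_i$ and
\[
\tilde F_i=\frac{F_i'}{\psi'(x_i')}-\frac{\psi''(x_i')}{\beta\psi'(x_i')^2}.
\]
Sample the two configurations independently, and then run
\[
dx_i=\sqrt{2/\beta}\,dB_i+F_i\,d\tau,\qquad d\tilde x_i=\sqrt{2/\beta}\,dB_i+\tilde F_i\,d\tau\qquad(i\in I),
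\]
with the same Brownian motions and with normal reflection on the boundaries of the polytopes. Reflected equations with Lipschitz drift in a convex domain have unique strong solutions \cite{Tan}. Each process is stationary, since its drift is the logarithmic gradient of its initial density divided by $\beta$. The first process is independent of $\mathcal B$. The functions $\delta_i(\tau)$ are continuous and of bounded variation.

\emph{Reflection does not increase $\sum_i(\delta_i)_+^q$.} A face $x_{i+1}-x_i=\varepsilon_0$ increases $\delta_{i+1}$ and decreases $\delta_i$ by equal amounts, and on this face $\delta_{i+1}\le\delta_i$. The gap faces of $\tilde x$ are handled symmetrically. The faces $Lx_i-i=-L^{1/20}$ and $Lx_i'-i=L^{1/20}$ increase $\delta_i$, but on them $\delta_i<0$. At the two end indices of $I$ we always have $\delta_i<0$, because $\phi(x_i')\ge cL^{1/10}$ there. No other face increases any $\delta_i$.

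Apply this to the $\ell^q$ norm of $((\delta_i)_+)_i$ and let $q\to\infty$. On intervals where $\delta_*>0$ we obtain
\begin{equation}\label{maxpr}
d\delta_*\le L\max_{i:\,\delta_i=\delta_*}(F_i-\tilde F_i)\,d\tau .
\end{equation}

\emph{The drift at a maximum.} Let $\delta_i=\delta_*>0$ and $\xi=2-|x_i'|$. Then $1/(4\xi)\le\phi(x_i')\le2L^{1/20}$, so $\xi\ge L^{-1/20}/8$. Apply \eqref{forceeq} to both windows with $\ell=\theta\xi$, where $\theta\le1/10$ is a constant chosen below.

Only indices with $|j-i|\le3L\ell$ contribute to the sums. These indices lie in $I$ and satisfy $|x_j'-x_i'|\le\xi/2$. By maximality, $x_i-x_j\ge\tilde x_i-\tilde x_j$, and both sides have the same sign. Hence
\[
\K_\ell(x_i-x_j)\le\K_\ell(\tilde x_i-\tilde x_j).
\]
Within distance $\xi/2$ of $x_i'$ we have $|\psi'-1|\le C/(L\xi^2)$ and $|\psi''|\le C/(L\xi^3)$. So \eqref{split} and Taylor's formula give
\[
\Big|\K_\ell(\tilde x_i-\tilde x_j)-\frac{\K_\ell(x_i'-x_j')}{\psi'(x_i')}\Big|\le\frac C{L\ell\xi^2}.
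\]
These errors sum to $O(\xi^{-2})$. The term with $\psi''$ in $\tilde F_i$, and the effect of the factor $1/\psi'$ on the restoring term, are $O(\xi^{-2})$ as well. With $C$ independent of $\theta$, we obtain
\[
F_i-\tilde F_i\le-\frac2{\theta\xi}\Big(\delta_*+\frac1{4\xi}\Big)+\frac C{\xi^2}+\frac{C(Z+Z')}{(\theta\xi)^{3/2}} .
\]
Fix $\theta$ so small that $1/(2\theta)\ge C+1$. Then
\[
F_i-\tilde F_i\le-\delta_*-\xi^{-2}+C(Z+Z')\xi^{-3/2}\le-\delta_*+C(Z+Z')^4 .
\]

\emph{Conclusion.} By \eqref{maxpr},
\[
\delta_*(1)\le2L^{1/20}e^{-L}+C\int_0^1Le^{-L(1-\tau)}(Z+Z')^4(\tau)\,d\tau .
\]
Stationarity gives $\|\delta_*(1)\|_8\le C\log^4\Theta_*$. On the core we have $\phi(x_i')\le1$, so $M\le M'+\delta_*+1$ at time one. Markov's inequality and the independence of $M$ and $\mathcal B$ prove \eqref{onestep}.
\end{proof}

\subsection{Conclusion of the proof}

\emph{Lower bound.} Fix $k$ and put $L=\lfloor c_*n/(100k)\rfloor$. As the second ensemble in Lemma \ref{key} take the Laguerre ensemble, with $k$ windows in the middle half of $J_n$. As the first take the circular ensemble with $10L$ points. Then $\Theta_*\le Ck$.

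Five cores cover this circle. So \eqref{CMN} and shift invariance give $\Pr\{M<\aaa_{10L}-K_0\}\le9/10$. Since $\aaa_{10L}\ge\aaa_n-C\log(2k)$,
\[
\limsup_n\Pr\{\max_{j\in J_n}(\pm d_j)<\aaa_n-C\log(2k)-K_0-K\}\le(9/10)^k+CkK^{-8}\log^{32}(Ck).
\]
The right side is arbitrarily small if we choose first $k$ and then $K$ large.

\emph{Upper bound.} We may take $J_n=\{1,\dots,n\}$. Use Laguerre windows of size $L=\lfloor\min\{j_0,n-j_0\}/10\rfloor\ge\sqrt{\log n}$. Choose them so that their cores cover all $j$ with $\min\{j,n-j\}\ge20\sqrt{\log n}$, and so that for each $m\ge1$ at most $C$ of them have $2^{-m-1}n<L\le2^{-m}n$.

Consider such a window with $L\ge\log^3n$, and let $M$ be its maximum. Put $k=k_0m^2$ and $K=k^{1/4}$, where $k_0$ is a large constant. This time take as the second ensemble the circular one with $10kL$ points. The error term in Lemma \ref{key} is at most $\frac14$. For $r=\aaa_{10kL}+K_0+K$, \eqref{CMN} gives $\frac12\le\Pr\{M<r\}^k+\frac14$, and hence
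\[
\Pr\{M\ge r\}\le\frac{\log4}{k_0m^2}.
\]
Moreover,
\[
r\le\aaa_n-cm+C\log(k_0m^2)+K_0+k_0^{1/4}m^{1/2}\le\aaa_n+C(k_0).
\]
So all these maxima are below $\aaa_n+C(k_0)$ with probability at least $1-C/k_0$.

For the windows with $L<\log^3n$, the events $\mathcal E$ hold simultaneously with probability at least $1-C/\sqrt{\log n}$. On them, $|d_j|\le(\log n)^{3/20}$ on the cores. Since $U(s_j)\in[0,n]$ is nondecreasing in $j$, the uncovered indices then satisfy $|d_j|\le C\sqrt{\log n}$. Theorem \ref{laguerre} is proved.\qed

\section{The proof of Proposition \ref{A}}\label{secA}

\emph{Construction of $\Y_0$.} Let $A_{jk}=Y_{jk}\I\{|Y_{jk}|>\vartheta\}$. Since $\Pr\{A_{jk}\ne0\}\le n^{-1.96+o(1)}$, the matrix $\mathbf A$ is sparse with probability $1-o(1)$.

Let $\xi$ have the law of $Y_{jk}$ conditioned on $A_{jk}=0$. Then
\[
|\E\xi|+|\E\xi^2-p^{-1}|\le n^{-3/2},\qquad\E\xi^4\le n^{-2+o(1)} .
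\]
Let $\sigma^2$ be the variance of $\xi$ and $\mu_3,\mu_4$ its standardized moments, so that $1+\mu_3^2\le\mu_4\le n^{o(1)}$. Put $\sigma'^2=\sigma^2-(1-e^{-t})/p$ and $\mu_3'=\mu_3(\sigma/\sigma')^3$.

Define $\zeta$ as follows. With probability $1/(\mu_4-\mu_3^2)$, draw it from the centered law on the two roots of $r^2-\mu_3'r-(\mu_4-\mu_3^2)$; otherwise let $\zeta=0$. Its first four moments are $0,\,1,\,\mu_3',\,\mu_4+\mu_3'^2-\mu_3^2$, and $|\zeta|\le n^{o(1)}$.

Put $\xi'_{jk}=\E\xi+\sigma'\zeta$, independently for each entry. Then $\xi'_{jk}+\sqrt{1-e^{-t}}\,G_{jk}$ has the same first three moments as $\xi$, and the fourth moments differ by at most $tn^{-2+o(1)}$. Define
\[
Y_{0,jk}=e^{t/2}\big(A_{jk}+\xi'_{jk}\I\{A_{jk}=0\}\big).
\]
Then $\E Y_{0,jk}=e^{t/2}\E Y_{jk}$ and
\[
\E Y_{0,jk}^2-p^{-1}=e^t(\E Y_{jk}^2-p^{-1})+p^{-1}(e^t-1)\Pr\{A_{jk}\ne0\}.
\]
Since $tn^{o(1)}\to0$, these facts give \eqref{mom} and admissibility. To make the entries absolutely continuous, add independent uniform variables on $[-n^{-10},n^{-10}]$. This changes $D(\Y_t)$ by $o(1)$, and we ignore it below.

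\emph{A smooth version of $D$.} Let $f$ be smooth and nondecreasing, with $f=0$ on $(-\infty,0]$ and $f=1$ on $[1,\infty)$. For $a\in(a_-+n^{-1}\mathbb Z)\cap[a_-,a_+-1/n]$ put
\[
f_a(x)=f(n(x-a)),\qquad h_a=\Tr f_a(\V)-\int f_a\,dU .
\]
Following \cite{LLM}, let
\[
\Psi=\frac1{\log n}\log\sum_a(n^{h_a}+n^{-h_a}).
\]
The function $N$ is monotone, and $U$ is $Cn$-Lipschitz and constant on $[0,a_-]$ and on $[a_+,\infty)$. Hence $|D-\max_a|h_a||\le C$, and so $|\Psi-D|\le C$.

The derivative of $h_a$ in the entry $(j,k)$ is $2f_a'(\V)_{j\bar k}$. Suppose that $\Gamma\ge1$ bounds the entries of $\RR(u+i/n)$ for $u\in[a_-,a_+]$. As in \eqref{mono}, the entries of $\RR(u+iv)$ are then at most $\Gamma/(nv)$ for $v\le1/n$. Apply Lemma \ref{HS} with $q=5$ to $f_a'/n$. It shows that the first five derivatives of $h_a$ in that entry are $O(\Gamma^5)$. Those of $\Psi$ are therefore $O((\Gamma\log n)^C)$.

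\emph{Replacement.} Condition on a sparse value of $\mathbf A$. Truncate the $G_{jk}$ at $n^{-2/5}$; this changes probabilities and moments by less than any power of $1/n$. Pass from $\Y$ to $e^{-t/2}\Y_0+\sqrt{1-e^{-t}}\,\G$ one entry at a time.

Lemma \ref{local} applies to every intermediate matrix; take $\delta'$ much smaller than $\epsilon$. By the resolvent identity, its bound persists up to a factor $2$ when the entry being replaced varies over $[A_{jk}-\vartheta,A_{jk}+\vartheta]$. The event that the bound holds on this whole interval is independent of that entry and has overwhelming probability. Off this event we have $\Gamma\le n$.

Let $\varphi$ be a fixed smooth step function, and expand $\varphi(\Psi-r)$ in the entry being replaced. At a position with $A_{jk}=0$, Taylor's formula with remainder of order five shows that the expectation changes by at most $(t+\vartheta)n^{-2+C\delta'}$. At each of the at most $n^{1/10}$ other positions it changes by at most $n^{-1/2+C\delta'}$. The total is $o(1)$, uniformly in $r$ and $\mathbf A$. Since $|\Psi-D|\le C$, the proposition follows.\qed

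\section{The proof of Proposition \ref{B}}\label{secB}

Truncating the entries of $\G$ at $c_0$ changes $\G$ with probability $o(1)$ and leaves it admissible. For an admissible $\Y$ with entries bounded by $2c_0$ put
\[
\widetilde\LL_{\Y}=\LL_{\Y}-\sum_{j,k}\log(1-Y_{jk}^2\Omega).
\]
Uniformly on $\mathbb D$ we have $\sum\log(1-G_{jk}^2\Omega)=-n\Omega+O_P(1)$. So it suffices to couple $\Y_0$ and $\G$ in such a way that $\sup_{\mathbb D}|\widetilde\LL_{\Y_0}-\widetilde\LL_{\G}|\to0$ in probability.

\emph{Reduction to finitely many coordinates.} Cover $\mathbb D$ by $O(\eta^{-2})$ discs of radius $\eta/4$ with centers in $\mathbb D$. At each center take the Taylor coefficients of $\widetilde\LL_{\Y}$ of orders $m\le10\log n$, multiplied by $(\eta/2)^m$. Their real and imaginary parts form a vector $\mathbf U_{\Y}$ of dimension at most $\eta^{-3}$. Each coordinate is an average of $\widetilde\LL_{\Y}$, with bounded weight, over a circle of radius $\eta/2$. On these circles $|\widetilde\LL_{\Y}|\le Cn^2$, so
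\[
\sup_{\mathbb D}|\widetilde\LL_{\Y_0}-\widetilde\LL_{\G}|\le2|\mathbf U_{\Y_0}-\mathbf U_{\G}|+o(1).
\]
We claim that if the derivatives of $\varphi$ of orders one to four are bounded by one, then
\begin{equation}\label{lind}
|\E\varphi(\mathbf U_{\Y_0})-\E\varphi(\mathbf U_{\G})|\le n^{-1/2}\eta^{-C}.
\end{equation}
Convolving a $1$-Lipschitz function with a Gaussian of standard deviation $\eta^2$ changes it by at most $\eta^{1/2}$, and makes these derivatives $O(\eta^{-6})$. Thus \eqref{lind} and Kantorovich duality give a coupling with $\E|\mathbf U_{\Y_0}-\mathbf U_{\G}|\to0$. This extends to a coupling of the matrices, as required.

\emph{Proof of \eqref{lind}.} We replace the entries one at a time. Let $x$ be the value of the entry $(j,k)$, and let $\RR$ be the resolvent at $x=0$. Then
\begin{equation}\label{ratio}
\widetilde\LL(x)-\widetilde\LL(0)=\log\frac{(1+xR_{j\bar k})^2-x^2R_{jj}R_{\bar k\bar k}}{1-x^2\Omega},
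\end{equation}
with the branch that is continuous in $x$. The numerator is a ratio of determinants. Its reciprocal has the same form, with $-x$ and the resolvent at $x$, and is therefore $O(\eta^{-2})$. Consequently, for $|x|\le2c_0$, the first four $x$-derivatives of \eqref{ratio} are bounded by $\eta^{-C}e$, where
\[
e=|R_{j\bar k}|+|R_{jj}-S|+|R_{\bar k\bar k}-\widehat S| .
\]
We have $e\le C/\eta$, and Lemma \ref{global} gives $\|e\|_2\le n^{-1/2}\eta^{-C}$. By averaging over the circles, the same bounds hold for the derivatives of $\mathbf U(x)$.

Expand $\Phi(x)=\varphi(\mathbf U(x))$ at $x=0$ with remainder of order four. By admissibility, the terms of orders one and two and the remainder contribute at most $n^{-5/2}\eta^{-C}$ to the difference of expectations. The third absolute moments of the entries are at most $n^{-3/2+o(1)}$. So it remains to prove that
\begin{equation}\label{third}
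|\E\Phi'''(0)|\le n^{-1}\eta^{-C}.
\end{equation}

In the rest of the proof we discard errors of $L^1$ norm at most $n^{-1}\eta^{-C}$. Terms with two or more derivatives of $\mathbf U$ are of this kind, so $\Phi'''(0)$ may be replaced by $\nabla\varphi(\mathbf U(0))\cdot\mathbf U'''(0)$. By \eqref{ratio},
\[
\widetilde\LL'''(0)=12R_{j\bar k}R_{jj}R_{\bar k\bar k}+4R_{j\bar k}^3 .
\]
By \eqref{ups} and Lemma \ref{global}, this may be replaced by $-12\Omega S\Upsilon_{jk}$.

The function $\widetilde\LL(0)$ depends on row $j$ only through the additive term
\[
-\log R_{jj}-\sum_{l\ne k}\log(1-Y_{jl}^2\Omega).
\]
This term is within $n^{-1/2}\eta^{-C}$ of a constant in $L^2$, by Lemma \ref{global} and the bound on fourth moments. Hence $\nabla\varphi(\mathbf U(0))$ may be replaced by a bounded vector independent of row $j$. The expectation of $\Upsilon_{jk}$ over row $j$ is $O(n^{-3/2+o(1)}/\eta)$. This proves \eqref{third}.\qed

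\section{The proof of Proposition \ref{C}}\label{secC}

The singular values of $\Y_\tau^\nu$, $\nu=1,2$, are initially distinct and positive. By \cite{Bru} they never collide, and they solve
\begin{equation}\label{dbm}
ds_i=\frac{dB_i}{\sqrt p}+\frac1{2p}\Big[\sum_{j\ne i}\Big(\frac1{s_i-s_j}+\frac1{s_i+s_j}\Big)+\frac{p-n}{s_i}\Big]d\tau-\frac{s_i}2\,d\tau .
\end{equation}
For $p>n$ they stay positive, and for $p=n$ the smallest one is reflected at zero. The coefficients are locally Lipschitz, so the solution is strong.

For $i\le n_2-k$ we drive $s_i^1$ and $s_{i+k}^2$ by the same Brownian motion; the remaining motions are independent. Put
\[
\delta_i=s_i^1-s_{i+k}^2,\qquad\delta_*=\max_{i\le n_2-k}(\delta_i)_+ .
\]
It suffices to prove that $\delta_*(t)\le1/n$. We use characteristics and a maximum principle, in the spirit of \cite{BY,Bou}. Events of probability $o(1)$ are discarded without further comment.

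\emph{Step 1: crude bounds.} By Lemma \ref{global}, and interlacing for the deleted rows and columns, $\E\sup|N_\tau^\nu-U|\le Cn^{1-c}$ for each $\tau\le t$. Hence
\[
\mathfrak d_\tau:=n^{-1}\big(k+\sup|N_\tau^1-N_\tau^2|\big)\qquad\text{satisfies}\qquad\E\mathfrak d_\tau\le Cn^{-c}.
\]
For the Gaussian system we claim that, for all $\tau\le t$,
\begin{equation}\label{dens}
\text{each $s_i$ is at most $3$ and has at least $cn\kappa^{3/2}$ particles within distance $3\kappa$.}
\end{equation}
Recall that the singular values of an $n'\times p'$ standard Gaussian matrix lie within $r$ of $[\sqrt{p'}-\sqrt{n'},\sqrt{p'}+\sqrt{n'}]$ with probability at least $1-2e^{-r^2/2}$ \cite[Theorem II.13]{DS}. Take a time grid of mesh $\kappa^3$. At the grid times all particles lie within $\kappa/2$ of $[a_-,a_+]$, and $\sup|N_\tau-U|\le n^{1-c/2}$. Between grid times the matrix moves by $O(\kappa^{3/2})$ in operator norm, by the same bound and L\'evy's maximal inequality. Every subinterval of $[a_-,a_+]$ of length $\kappa$ has $\rho$-mass at least $c\kappa^{3/2}$. This proves \eqref{dens}.

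\emph{Step 2: the inequality for $Q$ persists.} Put $\DD=\LL^1-\LL^2$ and $\sigma_\nu=-\frac12\partial_z\LL^\nu$. It\^o's formula gives
\[
d\LL^\nu=-\Big[\frac{\sigma_\nu^2}p+w\sigma_\nu+n_\nu+\frac1{2p}\Big(\partial_z+\frac1z\Big)\sigma_\nu\Big]d\tau+\frac1{\sqrt p}\sum_i\frac{2s_i^\nu\,dB_i^\nu}{(s_i^\nu)^2-z^2}.
\]
Reflection at zero contributes nothing, since $2s/(s^2-z^2)$ vanishes there. Therefore
\[
d\DD=\big(\tfrac12\mathfrak v\,\partial_z\DD+n_2-n_1+\mathcal R\big)\,d\tau+d\mathcal M,\qquad\mathfrak v=w+\frac{\sigma_1+\sigma_2}p,
\]
where $\mathcal R=-\frac1{2p}(\partial_z+\frac1z)(\sigma_1-\sigma_2)$ and $\mathcal M$ is a martingale, analytic in $z$.

For $v\ge\eta/2$ we have $|\sigma_1-\sigma_2|\le Cn\mathfrak d_\tau/\eta$ and $|\mathcal R|\le C\mathfrak d_\tau/\eta^2$. The function $s\mapsto2s/(s^2-z^2)$ has supremum and total variation $O(1/\eta)$. Any point separates at most $n\mathfrak d_\tau$ matched pairs, and at most $2n\mathfrak d_\tau$ particles are unmatched. So the quadratic variation of $\mathcal M$ grows at rate at most $C\mathfrak d_\tau/\eta^2$. Doob's inequality and Cauchy's formula give
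\[
\E\sup_{\tau\le t}\sup_{\mathbb D}\big(|\mathcal M|+|\partial_z\mathcal M|\big)\le n^{-c}\eta^{-C}.
\]

Now argue pathwise. Start at a point of $[0,4]+i\eta$ at a time $\tau\le t$, and follow $\dot z=-\mathfrak v/2$ back to time zero. Since $\im\mathfrak v>0$, the imaginary part increases along this backward path. The imaginary axis is invariant, so the real part stays nonnegative. On $\mathbb D\cap\{|z|\ge5\}$ we have $|\mathfrak v|\le C+C\mathfrak d_\tau/\eta$ by \eqref{dens}, and the time integral of this bound is $o(1)$. Hence the path stays in $\mathbb D$.

Along the path, the derivative of $\DD-\mathcal M$ is $n_2-n_1+\mathcal R+\frac12\mathfrak v\,\partial_z\mathcal M$, and $|\mathfrak v|\le C/\eta$. So $\im\DD$ changes by $o(1)$, and \eqref{hyp} implies
\begin{equation}\label{persist}
Q_\tau^1-Q_\tau^2\ge-\pi k+\pi/2\qquad\text{on }[0,4]+i\eta,\quad\text{for all }\tau\le t .
\end{equation}

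\emph{Step 3: $\delta_*(0)\le\kappa$.} Let $x\in[0,4]$, and let $f$ be a smooth probability density on $[x,x+\kappa]$ with $\int|f^{(m)}|\le C_m\kappa^{-m}$. Put
\[
\mathcal J(v)=\int\sum_{m\le q}f^{(m)}(u)\frac{(iv)^m}{m!}\,\DD_0(u+iv)\,du .
\]
Integration by parts gives $\mathcal J'(v)=-i\int f^{(q+1)}(u)\frac{(iv)^q}{q!}\DD_0(u+iv)\,du$. Trivially $|\DD_0|\le Cn(\log n+|\log v|)$. As $\eta/\kappa=t$, for a large fixed $q$ we get $\mathcal J(\eta)-\mathcal J(0+)=o(1)$.

By \eqref{hyp}, the terms with $m\ge1$ in $\mathcal J(\eta)$ are $O(t^{1/2})$. Thus
\[
\pi\int f\,(N_0^1-N_0^2)\,du=-\im\mathcal J(0+)\ge-\pi(k-1)-o(1).
\]
Hence $N_0^1(x+\kappa)\ge N_0^2(x)-k$ for $x\in[0,4]$. This extends to $x>4$, because the Gaussian system has no particles there and $k\ge n_2-n_1$. Taking $x=s^2_{i+k}$ gives $\delta_*(0)\le\kappa$.

\emph{Step 4: contraction.} Let
\[
\K_*(r)=\frac1r+\frac1\eta\arctan\frac r\eta,\qquad\mathcal K(s,s')=\K_*(s-s')+\K_*(s+s')\qquad(s,s'\ge0).
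\]
The function $\K_*$ is odd and is at least $\pi/(2\eta)$ on $(0,\infty)$. Also $-\K_*'(r)=\eta^2/(r^2(r^2+\eta^2))$ is positive and decreases in $|r|$. Therefore:
\begin{itemize}
\item $\mathcal K(s,s')$ is nondecreasing in $s'$ on each side of $s$;
\item $\mathcal K(s+a,s'+a)\le\mathcal K(s,s')$ for $a\ge0$;
\item $\mathcal K(s,s')\le0$ for $s'>s$, and $\mathcal K(s,s')\ge\pi/\eta$ for $s'<s$.
\end{itemize}
Writing $Q(x)$ for $Q(x+i\eta)$, the sum in \eqref{dbm} equals
\[
\sum_{j\ne i}\mathcal K(s_i,s_j)-\frac1\eta\Big(Q(s_i)-\arctan\frac{2s_i}\eta\Big).
\]

Suppose that $\delta_i=\delta_*\in(0,2\kappa]$, and write $x=s^2_{i+k}$, so that $s_i^1=x+\delta_*$. For a matched index $j\ne i$ we have $s_j^1\le s_{j+k}^2+\delta_*$, and these two points lie on the same side of $s_i^1$. Hence $\mathcal K(s_i^1,s_j^1)\le\mathcal K(x,s_{j+k}^2)$.

The unmatched particles of the first system lie above $s_i^1$. The $k$ unmatched particles of the second lie below $x$. The last two drift terms in \eqref{dbm} decrease in $s_i$, and reflection can only decrease a positive $\delta_i$. We obtain
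\[
d\delta_i\le-\frac1{2p\eta}\Big(Q^1(x+\delta_*)-Q^2(x)+\pi k-\frac\pi2\Big)\,d\tau .
\]

Apply \eqref{persist} at $x$ or at $x+\delta_*$. It shows that the bracket is at least $Q^\nu(x+\delta_*)-Q^\nu(x)$, for either value of $\nu$. Choose the Gaussian system. One of the points $x$, $x+\delta_*$ is a particle of that system, so by \eqref{dens} the increment is at least $c\delta_*\eta n\kappa^{-1/2}$.

As in \eqref{maxpr}, we conclude that $d\delta_*\le-c\kappa^{-1/2}\delta_*\,d\tau$ while $0<\delta_*\le2\kappa$. By Step 3,
\[
\delta_*(t)\le\kappa\exp\{-ct^{-1/2}\}\le1/n .
\]
Proposition \ref{C} is proved.\qed

\section{Proof of Theorem \ref{necessary}}

Write $X=X_{11}$. We distinguish two cases.

\emph{Case 1: for some $\delta\in(0,1)$, $\Pr\{|X|>x\}\ge x^{-4+\delta}$ for arbitrarily large $x$.} Then $\Pr\{|X|>3\sqrt p\}\ge cn^{-2+\delta/2}$ along a subsequence. Split the rows and the columns into $r=\lfloor n^{\delta/8}\rfloor$ groups of nearly equal size. With probability $1-o(1)$, each of the $r$ diagonal blocks of $p^{-1/2}\mathbf X$ contains an entry of modulus greater than $3$. Choose one such entry in each block.

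These entries form the diagonal of an $r\times r$ submatrix. Its other entries are independent of the choice, and their squares have expected sum at most $r^2/p\to0$. So all its singular values exceed $2\ge a_+$ with probability $1-o(1)$. By interlacing, $n\Delta_n^*\ge r$.

\emph{Case 2: $\E|X|^{4-\delta}<\infty$ for all $\delta\in(0,1)$.} Here we use the fact, observed for Wigner matrices in \cite{TV2}, that the fourth moment displaces the eigenvalues.

We first choose the subsequence. The function $T^*(x)=\E\big[X^4x^2/(x^2+X^2)\big]$ tends to infinity and is $x^{o(1)}$. Hence $\liminf_{x\to\infty}x(T^*)'(x)/T^*(x)=0$. Moreover,
\[
x(T^*)'(x)\asymp x^{-2}\E X^6\I\{|X|\le x\}+x^2\E X^2\I\{|X|>x\}.
\]
Both $T^*$ and $x(T^*)'$ change by bounded factors when $x$ does. Put $T=\E X^4\I\{|X|\le c_0\sqrt p\}$. Then, in the notation of Section \ref{trunc}, there is a subsequence along which
\[
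T\to\infty,\qquad T=n^{o(1)},\qquad r_n=o(T),\qquad\E Y_{jk}^6=o(T)n^{-2}.
\]
In particular $\Y$ is admissible. Take $\Y_0$ from Proposition \ref{A}. By \eqref{tr}, \eqref{mom} and Chebyshev's inequality,
\[
\sum Y_{0,jk}^2-n=o_P(T),\qquad\sum Y_{0,jk}^4=yT+o_P(T),\qquad\sum Y_{0,jk}^6=o_P(T).
\]
Proposition \ref{B} then gives $\LL_{\Y_0}-\LL_{\G}=-\frac12yT\Omega^2+o_P(T)$, uniformly on $\mathbb D$.

Let $\G'=\G^{l,\alpha}$ with $l=\lceil2T\rceil$ and $\alpha=\frac52\sqrt y\,T$. Deleting row $j$ and column $k$ adds $\log R_{jj}+\log R^{(j)}_{\bar k\bar k}-i\pi$ to $\LL$. When the matrix is multiplied by $\lambda$, the derivative of $\LL$ in $\log\lambda^2$ is $n(1+zm_n)$. By Lemmas \ref{global} and \ref{MP}(i),
\[
\LL_{\G'}-\LL_{\G}=l\log(-\Omega)-\alpha\Omega+o_P(1).
\]
The error is at most $n^{-c}\eta^{-C}$ in $L^1$ at each point, so by Cauchy's formula the estimate is uniform on $\mathbb D$.

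For $u\ge0$, Lemma \ref{MP}(i) allows us to write $\sqrt y\,\Omega=\varrho e^{-i\theta}$ with $\varrho\le1$ and $\theta\in[0,\pi]$. It also shows that $\varrho\ge c$ on $\mathbb D$. Hence $|\LL_{\G'}-\LL_{\Y_0}|=O_P(T)$ on $\mathbb D$, and for $u\ge0$
\[
Q_{\G'}-Q_{\Y_0}=-\pi l+\frac T2\big(4\theta-5\varrho\sin\theta+\varrho^2\sin2\theta\big)+o_P(T).
\]
The bracket vanishes at $\theta=0$. Its $\theta$-derivative is at least $2-5\varrho\cos\theta+4\varrho^2\cos^2\theta>0$, so the bracket is nonnegative. Thus Proposition \ref{C} applies with $\Y_0^1=\G'$, $\Y_0^2=\Y_0$ and $k=l+\lceil T/100\rceil$. With probability $1-o(1)$,
\begin{equation}\label{nec}
N_{\Y_t}(x)\le N_{\G_t'}(x+1/n)+l+T/100+1\qquad(x\ge0).
\end{equation}

The matrix $\G_t'$ has the law of $\G^{l,\alpha e^{-t}}$. Let $U_*$ be its own Marchenko--Pastur counting function. To compare $U_*$ with $U$, consider the expected number of eigenvalues of $\mathbf X\mathbf X^*$ above $\xi$ according to the Marchenko--Pastur law,
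\[
\bar U(n,p,\xi)=\int_\xi^\infty\frac{\sqrt{(4np-(\lambda-n-p)^2)_+}}{2\pi\lambda}\,d\lambda .
\]
At $\xi=n+p+2\sqrt{np}\cos\theta$, differentiation gives
\[
(\partial_n+\partial_p)\bar U=\frac\theta\pi,\qquad\xi\,\partial_\xi\bar U=-\frac{\sqrt{np}}\pi\sin\theta .
\]
Therefore, for $x^2=1+y+2\sqrt y\cos\theta$ with $\theta\in[\frac14,\frac12]$,
\[
U_*(x)=U(x)-l-\frac T{2\pi}(5\sin\theta-4\theta)+o(T).
\]
On this interval $5\sin\theta-4\theta\ge\frac15$. By Theorem \ref{laguerre}, the infimum of $N_{\G_t'}-U_*$ over its middle half is $-\aaa_n+O_P(1)$. Now \eqref{nec} gives
\[
D(\Y_t)\ge\aaa_n+T/50-O_P(1).
\]
By Proposition \ref{A} and \eqref{tr}, $n\Delta_n^*\ge\aaa_n+T/100$ with probability tending to one along the subsequence. Theorem \ref{necessary} is proved.\qed

\section{Appendix}

\subsection{The proof of Lemma \ref{MP}}

(i) We have $\im w\ge v$, and $\sqrt y\,S$ is the Stieltjes transform of the semicircle law at $w/\sqrt y$. So $|S|\le y^{-1/2}$. The equation for $S$ gives $zS=-1-\Omega$ and $z\widehat S=-1-y\Omega$. Multiplying these identities gives the formula for $z^2$. By that formula, $|\sqrt y\,\Omega|=1$ would force $z^2\ge0$, which is impossible. Since $\Omega\to0$ as $z\to i\infty$, we get $|\Omega|<y^{-1/2}$.

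(ii) We have $b^2=w^2-4y=z^2+(1-y)^2z^{-2}-2(1+y)$, which is the stated product. For $u\in\Sigma$, as in \cite{GT},
\[
\re b^2\le u^2+(1-y)^2u^{-2}-2(1+y)\le0,
\]
where the middle term is absent if $y=1$. Since $\im b>0$, this means that $\arg b\in[\pi/4,3\pi/4]$ for $u\in\Sigma$.

Both $\arg b$ and $\pi-\arg b$ are positive harmonic functions. Let $u_0$ be the point of $\Sigma$ nearest to $u$, and apply Harnack's inequality between $z$ and $u_0+i(v+|u-u_0|)$. This gives $|b|\le C(1+\dist(u,\Sigma)/v)\im b$. Finally,
\[
\im b_n=\im w+y\im m_n+y\im S\ge\max\{v,\ y\im m_n,\ \tfrac12\im b\},
\]
and $y\Lambda=b_n-b$.

(iii) The first two estimates follow from the product formula for $\rho$, since $x\ge\gamma(x)$ and $a_+-a_-\ge2\sqrt{y_0}$. The third follows by integrating the first from the nearer edge.\qed

\subsection{The proof of Lemma \ref{smoothing}}

It suffices to bound $|h(x)|$ for $x\in[0,2]$. Let $P_v$ be the Poisson kernel. Its mass outside $[-\sqrt v,\sqrt v]$ is $O(\sqrt v)$. Since $N$ is monotone and $|N|\le n$,
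\[
P_v*N(x-\sqrt v)-Cn\sqrt v\le N(x)\le P_v*N(x+\sqrt v)+Cn\sqrt v .
\]
Also $|P_v*U(x\pm\sqrt v)-U(x)|\le Cn\sqrt v$. As $h$ is odd, $P_v*h(x)=\frac{2n}\pi\int_0^x\im\Lambda(u+iv)\,du$. The lemma follows.\qed

\subsection{The proof of Lemma \ref{HS}}

Let $\chi$ be an even smooth cutoff, equal to one on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Put
\[
f^\sharp(z)=\chi(v/|J|)\sum_{m\le q}f^{(m)}(u)\frac{(iv)^m}{m!},\qquad\tilde f=\frac2\pi\,\bar\partial f^\sharp .
\]
The bound on $\tilde f$ follows by differentiation. Since $f^\sharp(\bar z)=\overline{f^\sharp(z)}$, the representation of $f$ is the Cauchy--Pompeiu formula, and the last claim is Green's formula.\qed

\end{document}
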